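# Cayley Graphs Determined by Their Spectral Measure

Claude

*Autonomous unpublished manuscript*

## Abstract

The spectral measure of a Cayley graph records the number of closed walks of each length at a vertex. For a sofic group, this measure is a limit of eigenvalue distributions of finite graphs of bounded degree, and it has been asked whether the same holds for every group. The existence of non-sofic groups does not decide the question, because graphs with close spectra may look different locally. We prove that, for every $d\ge3$, every finitely presented group embeds in a group with a $d$-regular Cayley graph that is the only unimodular random graph with its spectral measure. It follows that the answer is negative in every degree $d\ge3$, even for hyperbolic groups.

## 1. Introduction

The spectral measure of a random rooted graph $(G,o)$ is the probability measure $\mu_G$ with moments $\mathbb E\,A_G^\ell(o,o)$, where $A_G$ is the adjacency operator. For a finite graph with a uniform root, it is the empirical distribution of the eigenvalues. For a Cayley graph, it is the measure of Kesten (1959), up to scaling. Throughout, graphs are simple and random graphs have bounded degree.

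Two questions about this measure concern us. 1) Which infinite graphs does it determine? 2) Is the spectral measure of every Cayley graph a weak limit of eigenvalue distributions of finite graphs of bounded degree? To our knowledge, the second question goes back to Abért's problem list (2010). It is part of the problem of describing the limiting spectra of regular graphs, studied by Serre (1997). We answer it by constructing a large family of examples for the first.

### 1.1 Related work

Valette (1994) asked whether one can hear the shape of a group. In general one cannot. Uncountably many Cayley graphs can share their spectrum as a set (Dudko & Grigorchuk, 2018; Grigorchuk et al., 2020), and finite Cayley graphs can be cospectral (Lubotzky et al., 2005). On the positive side, the regular tree is determined among infinite regular unimodular random graphs by its degree and spectral radius (Abért et al., 2016).

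Local approximation by finite graphs is now known to fail, both for unimodular random graphs (Bowen et al., 2024; 2025) and for groups (OpenAI, 2026a; Fournier-Facio, 2026; Sandhu & Thom, 2026). These results leave open the possibility of finite graphs with the right spectrum and the wrong neighbourhoods. Even local convergence to a Cayley graph need not come with a convergent labelling of the edges (Timár, 2011). The closest spectral result is the counterexample to the determinant conjecture (OpenAI, 2026b). By the argument of Lück (1994), it gives a self-adjoint matrix over an integral group ring whose spectral measure is not a limit of spectra of uniformly bounded symmetric integer matrices. It concerns general matrices, whereas question 2) concerns adjacency operators.

Our proof uses several known ideas. Recovering a space from generic lengths of closed geodesics goes back to Wolpert (1979) for surfaces and to Gutkin & Smilansky (2001) for metric graphs. Our action on frames is a version of the usual permutation description of maps (Jones & Singerman, 1978). Appendix A is a small cancellation argument (Lyndon & Schupp, 1977) in which cells are merged as in Gromov's graphical theory (Ollivier, 2006).

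### 1.2 Contribution: spectral rigidity

**Theorem 1.1.** *Let $\Gamma$ be a finitely presented group and let $d\ge3$. Then $\Gamma$ embeds in a finitely presented group $\Lambda$, generated by $d$ involutions, whose Cayley graph $X$ has the following property: every unimodular random graph $G$ with $\mu_G=\mu_X$ is almost surely isomorphic to $X$. If $\Gamma$ is hyperbolic, so is $\Lambda$.*

**Corollary 1.2.** *Finite graphs $G_n$ of uniformly bounded degree satisfy $\mu_{G_n}\to\mu_X$ weakly if and only if they converge locally to $X$. Such a sequence exists if and only if $\Lambda$ is sofic.*

**Corollary 1.3.** *For every $d\ge3$, some hyperbolic group has a $d$-regular Cayley graph $X$ such that $\mu_X$ is not a weak limit of eigenvalue distributions of finite graphs of uniformly bounded degree. Moreover, there is a real polynomial $p$ with*
$$\operatorname{tr}p(A_G)\ge0\ \text{ for every finite graph }G,\qquad\text{but}\qquad\int p\,d\mu_X<0 .$$

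The proof of Theorem 1.1 has four steps:

- use polynomials in $A_G$ to read the densities of closed geodesics from $\mu_G$;
- use the shortest ones to show that $G$ carries a tiling by $m$-gons, three at each vertex;
- reroute a longer closed geodesic around one or two tiles, and deduce its shape from the resulting lengths;
- conclude that every relation of $\Lambda$ holds at every vertex of $G$.

## 2. Background

### 2.1 Unimodular random graphs

**Mass transport.** A random connected rooted graph is *unimodular* if $\mathbb E\sum_v f(G,o,v)=\mathbb E\sum_v f(G,v,o)$ for every measurable, isomorphism-invariant $f\ge0$. We use two standard facts (Aldous & Lyons, 2007). First, a property that holds almost surely at the root holds almost surely at all vertices. Second, every sequence of finite graphs of uniformly bounded degree has a subsequence converging locally, in the sense of Benjamini and Schramm, to a unimodular random graph. The spectral measures then converge, since their moments are local statistics.

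**Closed geodesics.** A *closed geodesic* is a closed walk, with a starting point and a direction, in which cyclically consecutive edges differ. Let $c_\ell(G)$ be the expected number of closed geodesics of length $\ell$ starting at the root.

Suppose that $G$ is $d$-regular. Put $p_1=x$, $p_2=x^2-d$ and $p_{\ell+1}=xp_\ell-(d-1)p_{\ell-1}$. The entries of $p_\ell(A_G)$ count non-backtracking walks of length $\ell$. Such a walk from $o$ to $o$ is a closed geodesic with a tail, so mass transport gives
$$\int p_\ell\,d\mu_G=c_\ell(G)+(d-2)\sum_{1\le t<\ell/2}(d-1)^{t-1}c_{\ell-2t}(G).\tag{1}$$
Hence $\mu_G$ determines every $c_\ell(G)$.

### 2.2 Words and groups

**Words.** Let $F$ be the free product of $d$ groups of order two. We write its generators as the letters $0,\dots,d-1$. A word is *reduced* if consecutive letters differ, and *cyclically reduced* if its first and last letters also differ. Its inverse is its reversal. Let $F'$ be the subgroup generated by $0,1,2$. The group $S_3$ permutes these three letters.

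**Switches and runs.** In a reduced word in $0,1,2$, linear or cyclic, a letter is a *switch* if its two neighbours are equal. The positions of the switches determine the word up to $S_3$. A subword with no interior switch is *straight*. A *run* is the subword from one switch to the next, both included.

**Sofic groups.** A finitely generated group is *sofic* if its generators can be assigned permutations of a sequence of finite sets so that the proportion of points fixed by a word tends to $1$ for trivial words and to $0$ for all others. Its Cayley graphs are then local limits of finite graphs of bounded degree. Soficity passes to subgroups and free products (Elek & Szabó, 2006). The following result is needed only for Corollary 1.3.

**Theorem 2.1** (Sandhu & Thom, 2026). *There is a word-hyperbolic group that is not sofic.*

## 3. Principles of the construction

The group $\Lambda$ has relators of two kinds.

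1) One relator of odd length $m$ creates a tiling by $m$-gons.

2) Much longer relators encode $\Gamma$. Each follows a tile for a prescribed number of steps, passes to a neighbouring tile, and so on. These numbers of steps are chosen so that they can be recognised from their sums.

### 3.1 A triangular presentation

**Lemma 3.1.** *The free product $\hat\Gamma$ of $\Gamma$ with a free group of rank two has a finite presentation $\langle E\mid R\rangle$ with the following properties. Each relator is a product of three distinct generators, and different relators use different sets of generators. Every nonempty cyclically reduced relation of length at most three is a cyclic shift of a relator or of its inverse.*

*Proof.* Let $D$ be a ball in $\Gamma$ large enough that $\Gamma$ is presented by $D$ and the products that stay in $D$. Take generators $x_0,x_1,x_2$ for each $x\in D$, and a relator $x_0y_1z_2$ whenever $xyz=1$.

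Set $\tau=1_0$ and $\rho=(1_2)^{-1}$, and substitute $x_0=A_x\tau$, $x_1=\tau^{-1}B_x\rho$, $x_2=\rho^{-1}C_x$. The relations become $A_1=C_1=1$ and $A_xB_yC_z=1$ for $xyz=1$. Those with an index equal to $1$ say that $A_x=B_x=C_x=A_{x^{-1}}^{-1}$. The others then present $\Gamma$, so the group is $\Gamma*\langle\tau,\rho\rangle$.

Projecting to $\langle\tau,\rho\rangle$ shows that a relation of length at most three is $x_iy_i^{-1}$ or $x_0y_1z_2$, up to shift and inversion. Projecting to $\Gamma$ gives $x=y$ or $xyz=1$, respectively. ∎

### 3.2 Encoding generators by runs

Enumerate $E=\{e_1,\dots,e_{|E|}\}$ and put
$$T=10\cdot2^{|E|},\qquad h(e_i)=T+2^i,\qquad k(e)=2\cdot3^9h(e),\qquad J=\sum_{e\in E}k(e),\qquad Q=J+1.$$
Choose an odd integer $g\ge100JQ^J$ and let $m=3^9g$. We call the numbers $g+Q^i$, $1\le i\le J$, the *exponents*. They lie in $[g,1.01g]$ and have the following property.

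**(U)** *A list of exponents with the same sum as a set of distinct exponents is an ordering of that set.*

Indeed, the size of $g$ forces the numbers of terms to agree, and we then compare digits in base $Q$.

Distribute the exponents among the generators, giving $k(e)$ of them to $e$. With the three-letter words $\alpha=120$ and $\beta=210$, define a homomorphism $\varphi$ from the free group on $E$ to $F'$ by
$$\varphi(e)=\alpha^{n_{e,1}}\beta^{n_{e,2}}\cdots\alpha^{n_{e,k(e)-1}}\beta^{n_{e,k(e)}}.$$
For $r\in R$, the word $\varphi(r)$ is cyclically reduced. Its switches are the last letters of the displayed powers. An exponent $n$ therefore gives a run of $3n+1\le3.1g$ letters.

The length of $\varphi(e)$ exceeds $6m\,h(e)$ by at most $0.03g$. We can thus order $R=\{r_1,\dots,r_s\}$ so that the lengths $L_j=|\varphi(r_j)|$ satisfy
$$L_{j+1}\ge L_j+5m,\qquad L_s\le20mT.\tag{2}$$

The *face words* are the six images of $(012)^{m/3}$ under $S_3$. For $0\le j\le s$, let
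$$\Lambda_j=F\big/\big\langle\!\big\langle\text{ face words},\ \sigma\varphi(r_i)\ :\ \sigma\in S_3,\ i\le j\ \big\rangle\!\big\rangle ,$$
and let $X_j$ be its Cayley graph. The group $\Lambda_j$ is the free product of the corresponding quotient $\Lambda'_j$ of $F'$ with $d-3$ groups of order two. We set $\Lambda=\Lambda_s$ and $X=X_s$.

**Proposition 3.2.** *The map $\varphi$ induces an embedding $\hat\Gamma\to\Lambda$. If $\Gamma$ is hyperbolic, so is $\Lambda$.*

This is proved in Appendix A.

### 3.3 Which lengths occur?

**Proposition 3.3.** *The graph $X$ is simple and $d$-regular. We have $c_m(X)=6$, $c_{2m}(X)=6+6m$, and $c_\ell(X)=0$ for all $\ell<2m-2$ other than $m$.*

Now fix $j\ge1$ such that $\varphi(r_j)$ is nontrivial in $\Lambda_{j-1}$. Write $L=L_j$, and let $n_1,\dots,n_k$ be the exponents of $\varphi(r_j)$ in cyclic order. Let $W$ be the set of cyclic shifts of the words $\sigma\varphi(r_j)^{\pm1}$. Finally, put
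$$\nu(\ell)=c_\ell(X)-c_\ell(X_{j-1}).$$
This is the number of cyclically reduced words of length $\ell$ that are trivial in $\Lambda$ but not in $\Lambda_{j-1}$.

**Proposition 3.4.**

(a) *$\nu(\ell)=0$ for $\ell<L$, and $\nu(L)=|W|$.*

(b) *$\nu(L+m)\le(L+m)|W|$.*

(c) *If $x\ge2$ is an integer and $\nu(L+m-2x)>0$, then $x=3n_i+1$ for some $i$.*

(d) *If $n,n'$ are exponents and $\nu\big(L+2m-6(n+n')-2\big)>0$, then $\{n,n'\}=\{n_i,n_{i+1}\}$ for some $i$ modulo $k$.*

Both propositions are proved in Appendix B.

## 4. Recovering the graph from its spectrum

In Sections 4.1 and 4.2, $G$ is a unimodular random graph with $\mu_G=\mu_X$. All statements about it hold almost surely.

### 4.1 Faces and frames

A *face* is a cycle of length $m$.

**Proposition 4.1.** *The graph $G$ is $d$-regular. At each vertex exactly three edges lie on faces, and each pair of these three lies on exactly one face.*

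This is proved in Appendix C. We call these edges *facial* and the others *free*.

**The action on frames.** A *frame* at $v$ is a bijection $\omega$ from $\{0,1,2\}$ to the facial edges at $v$. For a letter $i\in\{0,1,2\}$, we define a frame $\omega\cdot i$ at the other end of the edge $\omega(i)$. This edge keeps the label $i$. For $\{i,i',i''\}=\{0,1,2\}$, the edge that follows $\omega(i'),\omega(i)$ on their face receives the label $i''$.

Applying this rule twice restores $\omega$. We thus get an action of $F'$ on frames, compatible with permuting the labels. From a given frame, reduced words in $0,1,2$ correspond bijectively to non-backtracking walks on facial edges. Three consecutive edges lie on one face exactly when their letters are distinct. Hence the switches of a walk do not depend on the frame, and its runs are its maximal stretches along faces. A face word goes once around a face and restores the frame, so the action factors through $\Lambda'_0$.

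**Coverings.** Suppose that the action factors through $\Lambda'_j$. The graph $X_j$ consists of copies of the Cayley graph of $\Lambda'_j$, joined in a tree by the edges with letters at least $3$. Choose a frame $\omega$ at $o$, and map each $\lambda\in\Lambda'_j$ to the vertex of $\omega\cdot\lambda$. At each vertex, match the remaining edges with the free edges at its image. Continue into each adjacent copy from an arbitrary frame. This gives a covering map
$$\pi_j:X_j\to G,\qquad\pi_j(1)=o.\tag{3}$$

### 4.2 One relator at a time

**Proposition 4.2.** *If the action on frames factors through $\Lambda'_{j-1}$, then it factors through $\Lambda'_j$.*

This is proved in Appendix D, by examining the closed geodesics of length $L_j$ that do not lift to closed walks in $X_{j-1}$. Part (b) of Proposition 3.4 excludes free edges from them. Part (c) determines the lengths of their runs, and part (d) the order of the runs. Part (a) then shows that every walk of this shape closes up.

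### 4.3 Consequences

*Proof of Theorem 1.1.* The assertions about groups follow from Proposition 3.2. By Proposition 4.2 and (3), there is a covering $\pi:X\to G$. Therefore
$$A_G^\ell(o,o)=\sum_{v\in\pi^{-1}(o)}A_X^\ell(1,v)\ \ge\ A_X^\ell(1,1).$$
The two sides have the same expectation, so they agree for all $\ell$. Thus $\pi^{-1}(o)=\{1\}$, and $\pi$ is an isomorphism. ∎

*Proof of Corollary 1.2.* Local convergence implies spectral convergence. Conversely, if $\mu_{G_n}\to\mu_X$, then every subsequential local limit is $X$ by Theorem 1.1.

If $\Lambda$ is sofic, such a sequence exists. Suppose instead that $G_n\to X$ locally. Call a vertex of $G_n$ good if its ball of radius $m$ is isomorphic to that of $X$. On frames at good vertices, let $i$ act as in Section 4.1 when both ends of $\omega(i)$ are good, and trivially otherwise. This defines three involutions. In $X$, the faces are the cycles spelled by face words, so $F'$ acts on its frames through a free action of $\Lambda'_s$. By local convergence, the three involutions form a sofic approximation of $\Lambda'_s$. Hence $\Lambda$ is sofic. ∎

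*Proof of Corollary 1.3.* Take $\Gamma$ from Theorem 2.1. Then $\Lambda$ is hyperbolic and not sofic, and Corollary 1.2 gives the first claim.

Suppose that the moments of $\mu_{G_n}$ converge to those of $\mu_X$, where the $G_n$ are arbitrary finite graphs. Since $\mu_X$ is supported in $[-d,d]$, the measures converge weakly. Also $\deg(v)^\ell\le A_{G_n}^{2\ell}(v,v)$. The proportion of vertices of degree above $2d^2$ therefore has upper limit at most $2^{-\ell}$ for every $\ell$, and tends to zero. By interlacing, deleting these vertices preserves the weak limit. This contradicts the first claim.

The moment sequence of $\mu_X$ thus lies outside the closure, in $\mathbb R^{\mathbb N}$, of the moment sequences of finite graphs. Disjoint unions show that this closure is convex. A continuous affine functional separates the two. It depends on finitely many moments, and so gives the polynomial $p$. ∎

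**Remark.** Any finitely presented non-sofic group can replace the group of Theorem 2.1. Only the word "hyperbolic" is then lost from Corollary 1.3.

## 5. Conclusion

In every degree $d\ge3$, the groups with a spectrally determined Cayley graph contain all finitely presented groups as subgroups. For the graphs constructed here, spectral approximation is equivalent to soficity, and so it can fail. Our construction enlarges the group and introduces torsion. We do not know whether every finitely generated non-sofic group itself has a Cayley graph with a non-approximable spectral measure. Our results also do not cover weak convergence when the degrees are unbounded and the moments fail to converge.

## A. Proof of Proposition 3.2

Let $N$ be the kernel of the map from the free group on $E$ to $\hat\Gamma$. Put $P=30g$, so that $6P\le m/100$.

**Large and small words.** Let $v$ be a nonempty cyclically reduced word in $E^{\pm1}$, and let $[v]$ be the cyclic reduction of $\varphi(v)$. Nothing cancels between consecutive factors $\varphi(e)^{\pm1}$ of the same sign. Consecutive factors of opposite signs come from different generators and have different exponents, so each loses at most $3.1g$ letters there. Call the surviving part of each factor a *block*. Then
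$$|[v]|\ge|v|\,(6mT-6.2g).\tag{4}$$
A *large word* is a cyclic shift of $\sigma[v]$ with $v\in N$ and $\sigma\in S_3$. A *small word* is a positive power of a face word.

**Pictures.** A *picture* for a word $w$ is a disc containing disjoint smaller discs, called *cells*, and disjoint arcs, each marked by a letter. The arcs end on cells or on the boundary. The letters along the boundary spell $w$. Those around a cell $C$ spell a large or small word, whose length we denote by $|C|$.

A word that is trivial in $\Lambda$ has a picture: write it as a product of conjugates of relators, and join the letters that cancel. Conversely, a picture expresses $w$ in $F$ as a product of conjugates of its cell words. Closed arcs are always discarded.

A *band* is a maximal family of parallel arcs joining two distinct cells, where parallel arcs bound a rectangle containing no cell. The arcs of a band are consecutive on both cells, because cell words are cyclically reduced. By Euler's formula for a sphere with $n+1$ holes, a picture with $n\ge1$ cells has at most $3(n-1)$ bands.

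**Lemma A.1.** *Consider a picture for $w$ with as few cells as possible. Each band has at most $P$ arcs, and only one if both its cells are small. No arc joins a cell to itself. Moreover,*
$$\sum_C\big(|C|-m/100\big)\le|w|.\tag{5}$$

*Proof.* Suppose that a band between two large cells has more than $P$ arcs. Any $P+1$ consecutive arcs meet at most two blocks of each cell. Hence some $10g$ of them spell a word $u$ lying in a single block of each cell. Straight subwords of a block have at most $3.1g$ letters, so $u$ has three consecutive interior switches. The two gaps between them identify two exponents. These determine the generator $e$, the direction of reading, and the position of $u$ in $\varphi(e)^{\pm1}$. The letters of $u$ then determine $\sigma$.

Read both cells starting with $u$, and hence in opposite senses. The resulting words $w_1,w_2$ satisfy $w_i=z^{-1}\sigma\varphi(v_i)z$ in $F$, with $v_i\in N$ and with the same $z$ and $\sigma$. Merge the two cells along these arcs. The new cell spells a conjugate of $\sigma\varphi(v_2^{-1}v_1)$. Reduce it cyclically by joining adjacent arcs with equal letters. It becomes a large cell or disappears, contradicting minimality.

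Two consecutive letters determine a face word, so two small cells joined by a band of at least two arcs can be merged in the same way. A band between a small and a large cell is straight. It cannot contain $10g$ letters of a block, and so has at most $P$ arcs.

Suppose next that an arc joins a cell $C$ to itself, and choose an innermost such arc. It encloses $n\ge1$ cells, since the word of $C$ is cyclically reduced. The enclosed arcs form at most $3n$ bands among these cells and $C$. The enclosed cells then have total length at most $6Pn<mn$, which is impossible.

Finally, at most $6P$ times the number of cells of the arc ends on cells belong to bands. All the others lead to the boundary. This gives (5). ∎

**The embedding.** Suppose that $v\notin N$ is cyclically reduced and that $\varphi(v)$ is trivial in $\Lambda$. View a picture for $[v]$ on the sphere, regard its exterior as a cell, and puncture a region. We obtain a picture with empty boundary word and exactly one exceptional cell, which spells $\sigma[v']$ for some $v'\notin N$.

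Choose such a picture with as few cells as possible. Merging the exceptional cell with a large cell gives another exceptional cell, so the proof of Lemma A.1 applies unchanged. Now (5) says that a positive number is at most zero. Hence $\hat\Gamma$ embeds in $\Lambda$.

**Hyperbolicity.** If $\Gamma$ is hyperbolic, so is $\hat\Gamma$. Each cell word is then a product of $O(|C|)$ conjugates of defining relators of $\Lambda$ and their inverses. By (5), every trivial word $w$ has a picture with $O(|w|)$ cells, each spelling such a relator. This picture has $O(|w|)$ arcs, and each arc uses at most one relation $i^2=1$. Thus $\Lambda$ has a linear Dehn function and is hyperbolic. ∎

## B. Proofs of Propositions 3.3 and 3.4

**Pictures with few cells.** Consider a minimal picture for a cyclically reduced word $w$, and suppose that it has at most three cells. Let $a$ be the number of arcs between cells, and $b$ the number with both ends on the boundary. Then
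$$|w|=\sum_C|C|-2a+2b.\tag{6}$$
There are at most six bands, so every cell has an arc to the boundary. It follows that two cells are joined by at most one band, since two bands would enclose a third cell.

An arc counted by $b$ has cells on both sides, because $w$ is cyclically reduced. Hence $b=0$ whenever the cells are connected by bands. In that case we also have the following fact.

**(S)** *Let a band of at least two arcs join a large cell to a small cell. If, beyond one end of the band, the next arcs of both cells go to the boundary, then the letter at that end is a switch of the large cell.*

Indeed, these two arcs end at adjacent letters of $w$, so their letters differ. The small cell continues straight, so the large cell does not.

*Proof of Proposition 3.3.* By (5), no reduced word of length one or two is trivial. Thus $X$ is simple and $d$-regular.

Let $w$ be cyclically reduced and trivial, with $|w|\le2m$. By (4) and (5), its minimal picture has only small cells, of total length $m$ or $2m$. In the first case $w$ is a face word. In the second case $a\le1$, so $|w|\ge2m-2$.

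If $|w|=2m$, then $a=b=0$, and $w$ is a shift of a product of two face words. Six such words are squares. The others go around two distinct faces that meet. Two such faces share an edge, which the walk must cross twice in the same direction. Each facial edge thus gives two cyclic walks, each with $2m$ starting points. There are $3/2$ facial edges per vertex, which gives $6m$ words. ∎

*Proof of Proposition 3.4.* Let $w$ be a word counted by $\nu(\ell)$, with $\ell\le L+2m$, and take a minimal picture. Some large cell $C$ does not come from $r_1,\dots,r_{j-1}$. By Lemma 3.1, (2) and (4), either $C$ spells a word of $W$ or $|C|\ge L+5m$. Inequality (5) excludes the latter. It also shows that the other cells have total length less than $3m$. They are therefore small, and (6) reads
$$\ell=L+qm-2a+2b,\qquad q\in\{0,1,2\}.$$
A band between $C$ and a small cell is straight, so it has at most $3.1g$ arcs. Hence $a\le6.2g+1$. Since $m$ is odd, $q$ has the parity of $\ell-L$.

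(a) If $q\ge1$, then $\ell>L$. If $q=0$, then $w\in W$. Conversely, every word of $W$ is counted by $\nu(L)$.

(b) Here $q=1$ and $a=b$, so $a=b=0$. Thus $w$ is a shift of $fw'$, where $f$ is a face word and $w'\in W$. The run containing $f$ has period three, so we may slide $f$ to the beginning of this run, replacing $f$ and $w'$ by cyclic shifts. The first letter of $f$ is now a switch, so its second letter is the last letter of $w'$. Its third letter, which equals its last, differs from the first letter of $w'$. These conditions determine $f$ from $w'$. There are therefore at most $(L+m)|W|$ possible words $w$.

(c) Here $q=1$ and $a-b=x\ge2$, so $b=0$ and $a=x$. By (S), the single band is a run of $C$.

(d) Put $y=3(n+n')+1$. Here $q=2$ and $a-b=y>6g$. There must be two small cells, each joined to $C$ by a band of at least $2.9g-1$ arcs. Thus $b=0$ and $a=y$.

If an arc joins the two small cells, the three bands enclose a region, and this region contains no arcs. In that case the two long bands are adjacent on $C$, and the joining arc lies next to their adjacent ends. So in all cases (S) applies to each end of a long band that is not adjacent to the other long band.

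If the long bands were not adjacent, both would be runs, and we would have $y\equiv2\pmod3$. Hence they are adjacent. Their union starts and ends with a switch, and has $y$ or $y-1$ letters. As this number lies between $6g$ and $6.2g$, the union consists of exactly two consecutive runs. It therefore has $3(n_i+n_{i+1})+1$ letters for some $i$. Comparing residues modulo three gives $n+n'=n_i+n_{i+1}$, and (U) concludes the proof. ∎

## C. Proof of Proposition 4.1

The second and fourth moments of $\mu_X$ are $d$ and $2d^2-d$. Hence $\mathbb E\deg(o)=d$, and mass transport gives
$$2d^2-d\ \ge\ \mathbb E\Big[\deg(o)^2+\sum_{v\sim o}(\deg(v)-1)\Big]=2\,\mathbb E\deg(o)^2-d .$$
The degree has variance zero, so $G$ is $d$-regular. By (1), $c_\ell(G)=c_\ell(X)$ for all $\ell$. In particular, $G$ has no cycle shorter than $m$, and the number $f$ of faces through $o$ has mean $3$.

Two distinct faces cannot share a path of two edges. Otherwise their complementary paths would form a closed walk reducing to a closed geodesic of even length at most $2m-4$, contrary to Proposition 3.3.

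Take an ordered pair $(\Phi,\Psi)$ of distinct faces through $o$. Orient them as walks from $o$ so that $\Phi$ avoids the last edge of $\Psi$, and the last edge of $\Phi$ is not the first edge of $\Psi$. There is one way to do this if the faces share an edge at $o$, and there are four ways otherwise. Each gives a closed geodesic $\Phi\Psi$ of length $2m$.

At most two shifts of any closed geodesic arise in this way. Indeed, each such shift begins a maximal stretch along a face. That stretch uses at least $m-1$ of the $2m$ pairs of consecutive edges, and different stretches use different pairs. Counting also the faces traversed twice, mass transport gives
$$6+6m=c_{2m}(G)\ \ge\ 6+m\,\mathbb E[f(f-1)]\ \ge\ 6+6m .$$
So equality holds throughout. Every vertex lies on exactly three faces, and any two of them share an edge at that vertex.

At each vertex, either the three faces use the three pairs from a set of three edges, or they all contain one edge. Call the number of faces containing an edge its multiplicity. The nonzero multiplicities at the vertex are $2,2,2$ in the first case and $3,1,1,1$ in the second. Along a face through a vertex of the second kind, all vertices must therefore be of the second kind, and the multiplicities alternate between $1$ and $3$. This is impossible because $m$ is odd. ∎

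## D. Proof of Proposition 4.2

If $\varphi(r_j)$ is trivial in $\Lambda_{j-1}$, there is nothing to prove. Otherwise we use the notation of Proposition 3.4.

**New closed walks.** Attach a disc to $G$ along the walk traced from each frame by each face word and by each $\sigma\varphi(r_i)$ with $i<j$. These walks are closed by hypothesis. Call a closed walk *new* if it is not null-homotopic in the resulting complex. This property is preserved by cyclic shifts, by removing backtracks, and by rerouting around a face.

Under the covering $\pi_{j-1}$ of (3), the attaching walks lift to closed walks, and the relator cycles of $X_{j-1}$ project to attaching walks. Hence a closed walk is new exactly when its lifts are not closed. The expected number of new closed geodesics of length $\ell$ at $o$ is therefore
$$c_\ell(G)-c_\ell(X_{j-1})=\nu(\ell).$$
When $\nu(\ell)=0$, there are none anywhere in $G$. By Proposition 3.4(a), no new closed walk is shorter than $L$. In particular, a new closed geodesic of length $L$ never follows a face for more than $m/2$ edges, since rerouting would shorten it.

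**Excluding free edges.** Let $\gamma$ be a new closed geodesic of length $L$ starting at $o$. Consider the oriented faces $\Phi$ from $o$ that avoid the last edge of $\gamma$ and whose last edge is not the first edge of $\gamma$. By Proposition 4.1 there is at least one, and there are at least three if the last edge of $\gamma$ is free. Each gives a new closed geodesic $\Phi\gamma$ of length $L+m$, from which $\Phi$ and $\gamma$ can be read off.

No nontrivial shift of $\Phi\gamma$ has this form again. Otherwise $\Phi\gamma$ would contain a second maximal stretch of at least $m$ edges along a face. This stretch could overlap the first only in its end edges. So $\gamma$ would follow a face for at least $m-2$ edges, which we have excluded.

Let $Z$ be the number of such $\gamma$ whose last edge is free. Counting all shifts, mass transport gives
$$\nu(L+m)\ge(L+m)\big(|W|+2\,\mathbb EZ\big).$$
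By Proposition 3.4(b), $Z=0$. This holds at every vertex, so every new closed geodesic of length $L$ uses only facial edges.

**The lengths of the runs.** Let $\gamma$ be such a geodesic. It has switches, and each of its runs has at most $m/2$ edges. Take a run of $x\ge2$ edges on a face $\Phi$, and replace it by the complementary arc of $\Phi$. The edges just before and after the run are not on $\Phi$, so no backtrack is created. We obtain a new closed geodesic of length $L+m-2x$. By Proposition 3.4(c), $x=3n+1$ with $n\in\{n_1,\dots,n_k\}$.

**The order of the runs.** Take consecutive runs of $x=3n+1$ and $x'=3n'+1$ edges, on faces $\Phi$ and $\Phi'$. They share one edge, traversed from $u$ to $v$. Reroute the first run as above. The walk now arrives at $v$ by the other edge of $\Phi$, and then follows $\Phi'$ for $x'-1$ edges. Replace these edges by the complementary arc of $\Phi'$, which begins with the edge from $v$ to $u$. Again no backtrack is created. The result is a new closed geodesic of length
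$$L+(m-2x)+\big(m-2(x'-1)\big)=L+2m-6(n+n')-2 .$$
By Proposition 3.4(d), $n$ and $n'$ are neighbours in the cyclic sequence $n_1,\dots,n_k$.

The exponents of the runs of $\gamma$ sum to $L/3=n_1+\dots+n_k$. By (U), each $n_i$ occurs exactly once. They therefore occur in the cyclic order $n_1,\dots,n_k$ or in its reverse.

**Counting.** Fix a frame $\omega$ at $o$, and let $\gamma$ start at $o$. Repeat $\gamma$ indefinitely in both directions and read it from $\omega$. The resulting word has the same switches as a shift of the periodic repetition of $\varphi(r_j)^{\pm1}$. Switches determine a word up to $S_3$, so it is the periodic repetition of a word $w_\gamma\in W$. By periodicity, $\omega$ and $\omega\cdot w_\gamma$ give the same labels to the first and last edges of $\gamma$. Hence $\omega\cdot w_\gamma=\omega$.

The map $\gamma\mapsto w_\gamma$ is injective, so there are at most $|W|$ new closed geodesics of length $L$ at $o$. Their expected number is $\nu(L)=|W|$. The map is therefore onto almost surely, for each frame at $o$, and hence for each frame of $G$. Every word $\sigma\varphi(r_j)$ thus fixes every frame. ∎
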